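\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{{\mathbb S^2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\nS}{\nabla_{\!S}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sh}{\mathsf h}
\newcommand{\sg}{\mathsf g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bv}{\mathbf v}
\newcommand{\bt}{\mathbf t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
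\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rin}{\rho^{\rm in}}
\newcommand{\rout}{\rho^{\rm out}}
\newcommand{\muin}{\mu^{\rm in}}
\newcommand{\muout}{\mu^{\rm out}}

\title{On Leonardo da Vinci's paradox for viscous drops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gravity acts along the vertical, and a homogeneous drop has no handedness. We prove that such a drop can nevertheless fall along a helix, as an exact solution of the three-dimensional two-phase Navier--Stokes equations with gravity and surface tension. For a nonempty open set of physical parameters we construct near-spherical drops that fall vertically, along an inclined line, and along a circular helix. We also prove that the two rectilinear falls are linearly unstable. No spectral hypothesis and no numerical computation are used. The parameters describe a drop that is much heavier and much more viscous than the surrounding fluid.

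The proof reduces the free boundary problem to a balance of torques for the spin of the drop. Three effects enter this balance at the same order: viscous friction, the inertial torque on the deformed drop, and a coupling of translation and rotation that is quadratic in the deformation. All three are computed explicitly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A bubble or drop released in a fluid at rest is driven along the vertical, and the only shape it prefers is the sphere. Even so, bubbles and drops are seen to travel along inclined lines, zigzags and helices. Leonardo da Vinci recorded this for air in water, and the phenomenon is now called Leonardo's paradox \cite{Pro}.

The standard model consists of the two-phase Navier--Stokes equations with gravity and surface tension. Computations show that the straight path of a bubble becomes unstable above a critical size \cite{MM,HE,BFM}. Related transitions have been computed for drops \cite{Shi} and for rigid spheres \cite{JDB}. This leaves two mathematical questions. Does the model have helical solutions? Can its vertical solution be unstable?

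Gebhard, Niebel and Seis \cite{GNS} recently constructed helically moving bubbles and drops in a model without gravity and viscosity. They do not treat the instability of the straight path. Their equations are conservative, and the amplitude of the spiral is a free parameter. With viscosity, rotation is damped, while gravity exerts no torque about the centroid. A persistent spiral therefore requires the flow to generate its own torque.

We answer both questions affirmatively for the viscous, gravity-driven model. Here is a first version of the result.

\begin{theorem}\label{thm:informal}
There is a nonempty open set of positive values of the densities $\rin,\rout$, the viscosities $\muin,\muout$, the surface tension $\sigma$, the gravitational acceleration $g$ and the volume of the drop, for which the two-phase Navier--Stokes equations \eqref{eq:NS} have the following classical solutions with near-spherical interface:
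\begin{enumerate}[(i)]
\item a steady vertical fall, which is linearly unstable;
\item a steady fall along an inclined line, which is linearly unstable;
\item a screw motion in which the centroid traces a circular helix, and its mirror image.
\end{enumerate}
Every sufficiently large density ratio $\rin/\rout$ occurs in this set.
\end{theorem}

Our drops are very heavy and very viscous compared with their surroundings, far beyond the ratios of common experiments. The theorem does not cover an air bubble in water, whose path instability occurs at Reynolds numbers of several hundred. We also do not prove that the helical fall is stable; see Remark~\ref{rem:stab}.

\subsection*{The two-phase Navier--Stokes equations}

Let $e=e_3$ point in the direction of gravity. The drop is bounded and the outer fluid fills the rest of $\R^3$. The density $\rho$ and the viscosity $\mu$ are constant in each phase, and $\rin>\rout$. We write $\sD$ for the symmetric gradient and $\llbracket f\rrbracket=f^{\rm in}-f^{\rm out}$. The interface $\Gamma$ has outer normal $n$, normal velocity $V_\Gamma$ and mean curvature $H=\Div_\Gamma n$. The velocity $\mathsf u$ and the stress $\Sigma=2\mu\sD\mathsf u-\mathsf pI$ satisfy
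\begin{equation}\label{eq:NS}
\begin{aligned}
&\rho(\partial_t\mathsf u+\mathsf u\cdot\nabla\mathsf u)=\Div\Sigma+\rho ge,\quad \Div\mathsf u=0&&\text{in }\R^3\setminus\Gamma(t),\\
&\llbracket\mathsf u\rrbracket=0,\quad \mathsf u\cdot n=V_\Gamma,\quad \llbracket\Sigma\rrbracket n=-\sigma Hn&&\text{on }\Gamma(t),
\end{aligned}
\end{equation}
and $\mathsf u\to0$ at infinity. The volume of the drop is $4\pi R^3/3$.

\subsection*{The free boundary problem in the moving frame}

With the Stokes speed $V_s=2(\rin-\rout)gR^2/(9\muout)$, the dimensionless parameters are
\[
m=\frac{\muout}{\muin},\qquad \delta=\frac{\muout V_s}{\sigma},\qquad
\Rey=\frac{\rout V_sR}{\muout},\qquad \eps=\frac{\rin\,mV_s\,R}{\muin}.
\]
Thus $\delta$ is the capillary number, and $\Rey$ and $\eps$ are the outer and inner Reynolds numbers.

We use coordinates $y$ centred at the centroid. In units of $V_s$, let $V$ be the velocity of the centroid, $v$ the outer velocity and $V+mu$ the inner velocity. Put $T(u,p)=2\sD u-pI$. As shown in Appendix~\ref{app}, \eqref{eq:NS} becomes the following system for solenoidal fields $u,v$:
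\begin{equation}\label{eq:evol}
\begin{aligned}
&\eps(\partial_tu+u\cdot\nabla u+m^{-1}\dot V)=\Div T(u,p)+\tfrac92e&&\text{in }\Omega,\\
&\Rey\,(m\partial_tv+(v-V)\cdot\nabla v)=\Div T(v,q)&&\text{in }\R^3\setminus\overline\Omega,\\
&v=V+mu,\qquad u\cdot n=V_\Gamma&&\text{on }\Gamma,\\
&T(u,p)n=T(v,q)n-\delta^{-1}(H-2)n&&\text{on }\Gamma,\\
&v\to0\text{ at infinity},\qquad |\Omega|=\tfrac{4\pi}3,\qquad\textstyle\int_\Omega y=0.
\end{aligned}
\end{equation}

Let $\mathcal R_t$ be the rotation about $e$ through the angle $t$. A \emph{relative equilibrium} is a solution whose state at time $t$, including $V$, is its initial state rotated by $\mathcal R_{\alpha t}$. Write $\alpha=m\chi/\eps$ and $\cZ u=e\times u-(e\times y)\cdot\nabla u$. Relative equilibria are the solutions of
\begin{equation}\label{eq:steady}
\begin{aligned}
&\eps u\cdot\nabla u+m\chi\cZ u+\chi e\times V=\Div T(u,p)+\tfrac92e&&\text{in }\Omega,\\
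&\Rey\,(v-V)\cdot\nabla v+\Rey\,m\alpha\,\cZ v=\Div T(v,q)&&\text{in }\R^3\setminus\overline\Omega,\\
&v=V+mu,\qquad (u-\alpha e\times y)\cdot n=0&&\text{on }\Gamma,
\end{aligned}
\end{equation}
together with the last two lines of \eqref{eq:evol}, which we count as part of \eqref{eq:steady}. The physical angular velocity is $\chi\muout/(\rin R^2)$.

Let $V_\perp$ be the horizontal part of $V$. If $V_\perp\ne0$ and $\chi=0$, the centroid moves along an inclined line. If $V_\perp\neq0$ and $\chi\ne0$, it moves along a helix of radius $R|V_\perp|/(m|\alpha|)$ and pitch $2\pi R\,V\cdot e/(m|\alpha|)$.

\subsection*{Parameters and main results}

We describe the interface as $\{(1+h(\omega))\omega:\omega\in\Sph\}$ and write $z=e\cdot\omega$. The \emph{spin} $k\in\R^3$ of the drop is defined by
\begin{equation}\label{eq:spin}
\int_\Omega y\times u=\frac{4\pi}{15}k .
\end{equation}
We fix the constants
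\[
s_2=\frac{20}{19},\qquad s_3=\frac{35}{22},\qquad \theta=\frac{s_3}{4s_2}=\frac{133}{352},\qquad c_0=\frac{3\pi}{8960\,s_3^2},
\]
and replace $\Rey$ and $m$ by two positive parameters $\kappa$ and $\gamma$:
\begin{equation}\label{eq:scaling}
\Rey=\bar r\eps,\quad m=\bar m\eps^2,\qquad
\bar r=\frac{1280\,s_2c_0}{29\pi}\,\kappa\delta^2,\quad \bar m=\frac{c_0}{4\pi}\,\gamma\delta^4 .
\end{equation}
The possible spins are governed by the polynomials
\begin{align*}
P(X,Y)&=(X+Y)(X+2Y)+\tfrac54X-8Y+6+\theta(2X-Y+1),\\
E(X,Y)&=X(X+Y-3).
\end{align*}
Let $X_\gamma>3$ solve $E(X_\gamma,0)=\gamma$, and define two thresholds by
\[
\kappa_1(\gamma)=\gamma+P(0,0)\ <\ \kappa_2(\gamma)=\gamma+P(X_\gamma,0).
\]

\begin{theorem}\label{thm:exist}
Let $\mathcal C$ be a compact set of pairs $(\kappa,\gamma)\in(0,\infty)^2$ with $\kappa\ne\kappa_1(\gamma),\kappa_2(\gamma)$. There is $\delta_0>0$, and for every $\delta_1\in(0,\delta_0)$ there is $\eps_0>0$, such that for
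\[
(\kappa,\gamma)\in\mathcal C,\qquad \delta_1\le\delta\le\delta_0,\qquad 0<\eps<\eps_0
\]
problem \eqref{eq:steady} has the following classical solutions.
\begin{enumerate}[(i)]
\item An axisymmetric \emph{vertical fall}, with $\chi=0$, $k=0$ and $V_\perp=0$.
\item If $\kappa>\kappa_1(\gamma)$, an \emph{oblique fall}, with $\chi=0$ and
\[
k=\bigl(\sqrt{X_o}+O(\delta)\bigr)e_1,\qquad V_\perp=-\frac{\eps\delta^2}{320s_2}\bigl(\sqrt{X_o}+O(\delta)\bigr)e_2 .
\]
Here $X_o$ is the positive solution of $P(X_o,0)=\kappa-\gamma$.
\item If $\kappa>\kappa_2(\gamma)$, a \emph{helical fall}, with $k=(\sqrt{X_*},0,\sqrt{Y_*})+O(\delta)$ and
\begin{gather*}
\delta\chi=-\frac{15\sqrt{Y_*}}{2\gamma}\bigl(4s_2\kappa+s_3(X_*+Y_*-1)\bigr)+O(\delta),\\
V_\perp+\tfrac29\chi\,e\times V_\perp=-\frac{\eps\delta}{160}\bigl(\sqrt{X_*Y_*}\,e_1+O(\delta)\bigr).
\end{gather*}
Here $(X_*,Y_*)$ is the unique solution in $(0,\infty)^2$ of
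\begin{equation}\label{eq:alg}
P(X,Y)=\kappa-\gamma,\qquad E(X,Y)=\gamma .
\end{equation}
In particular, $\chi\ne0$ and $V_\perp\ne0$.
\end{enumerate}
In all three cases $V\cdot e=1+O(\delta)$ and
\[
h=\frac{\eps\delta}{32}\Bigl(z^2-(k\cdot\omega)^2+\frac{|k|^2-1}{3}+O_{C^3(\Sph)}(\delta)\Bigr).
\]
The constants in the $O(\delta)$ terms depend only on $\mathcal C$.
\end{theorem}

We call a steady solution \emph{linearly unstable} if the linearisation of \eqref{eq:evol} about it has a nonzero solution proportional to $\exp(st)$ with $s>0$. The linearisation is taken on the fixed domains of Section~\ref{sec:setup}. We require the perturbations of the velocities and pressures to lie in $H^4$ and $H^3$ of each phase, so that they have finite energy.

\begin{theorem}\label{thm:unstable}
After decreasing $\delta_0$ and $\eps_0$, the vertical fall is linearly unstable if $\kappa>\kappa_1(\gamma)$, and the oblique fall is linearly unstable if $\kappa>\kappa_2(\gamma)$. The physical growth rate is $\nu\muout/(\rin R^2)$, where, respectively,
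\[
\nu=\frac{15}{\gamma}\bigl(\kappa-\kappa_1(\gamma)\bigr)+O(\delta),\qquad
\nu=\frac{15}{\gamma}\bigl(E(X_o,0)-\gamma\bigr)+O(\delta).
\]
In the growing mode of the vertical fall, the centroid has a nonzero horizontal velocity.
\end{theorem}

\begin{remark}
If the two fluids and $g$ are fixed, then $\kappa\propto R^{-4}$ and $\gamma\propto R^{-14}$. Moreover, $\kappa_1(\gamma)/\gamma\to1$ and $\kappa_2(\gamma)/\gamma\to2$ as $\gamma\to\infty$. For suitable fluids, both thresholds are therefore crossed by increasing the size of the drop.
\end{remark}

\subsection*{Idea of the construction}

At $\eps=0$ the drop is a sphere. It contains a Hill vortex, to which any rigid rotation $\frac12k\times y$ can be added. We prescribe $k$, solve all equations except the balance of torque, and compute the torque, which is of order $\eps^2$.

The inertia of the Hill vortex stretches the drop along the vertical. A horizontal spin tilts this elongation, because the shape needs time to relax. The inertia of the outer fluid turns a tilted elongated body further away from the vertical, and so reinforces the spin. This effect is measured by $\kappa$ and produces the oblique fall.

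A faster spin flattens the drop about the spin axis. The surface flow converts part of this flattening into a deformation of degree three. The two deformations together produce a torque about the vertical, as on a propeller. This torque is described by $E$. It sustains a vertical component of the spin, and the inclined spin axis then precesses. The lift on the drop turns with that axis, which gives the helix.

The main analytic difficulty is that the translation and the rotation of the frame are singular perturbations of the outer problem. The flow past the sphere is changed by inertia at an order larger than that of the torque. We therefore compare with an exact axisymmetric Navier--Stokes flow, in a norm which is weak at low frequencies. We conclude by a degree argument, which needs only continuous dependence on the motion of the frame.

\subsection*{Mathematical context}

Steady vertical falls of a drop were studied by Bemelmans \cite{Bem} and Solonnikov \cite{Sol}. Eiter, Kyed and Shibata \cite{EKS} constructed them in an unbounded fluid for a small density difference, and named stability and bifurcation as further goals. For a rigid sphere, Galdi \cite{Gal1,Gal2} obtained steady and time-periodic bifurcation under hypotheses on the spectrum of the linearisation. A rigid body of chiral shape may perform a screw motion \cite{HB}, but then no symmetry is broken. We know of no earlier proof of path instability, or of a non-vertical fall, for a drop governed by \eqref{eq:NS}.

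The search for near-spherical helical relative equilibria through a finite-dimensional reduction follows \cite{GNS}. Several ingredients of the torque are known from formal asymptotics. The inertial deformation of a falling drop is due to Taylor and Acrivos \cite{TA}, and the transport of shape modes to Kojima, Hinch and Acrivos \cite{KHA}. The inertial torque on a near-sphere was found by Cox \cite{Cox}. For the resistance of a deformed sphere see \cite{Bre}, and \cite{CNS} for the second order. We derive all the coefficients we need. The feedback behind the first threshold is analogous to Quincke rotation in an electric field \cite{Qui}. Exterior flows in a screw frame are studied, for example, in \cite{GS}. Our estimates use a variant of the pseudomeasure norms of \cite{LS,CK}.

\section{Functional-analytic and geometric setup}\label{sec:setup}

\subsection{Conventions}

Throughout, $(\kappa,\gamma)\in\mathcal C$, $|k|\le M$ and $|\chi|\le M/\delta$, where $M$ is large and depends only on $\mathcal C$. Landau symbols in $\eps$ refer to the limit $\eps\to0$. They are uniform in these parameters and in $\delta\in[\delta_1,\delta_0]$. By \eqref{eq:scaling},
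\[
\Rey=O(\eps),\qquad m=O(\eps^2),\qquad \alpha=O(\eps),\qquad \beta:=\Rey\,m\alpha=O(\eps^4).
\]
\emph{Axisymmetric} means invariant under all orthogonal maps that fix $e$, including reflections. Torques and spins are axial vectors, so they vanish for axisymmetric flows. Integrals without a specified domain are taken over $\Sph$.

\subsection{Fixed domains}

Let $B_\varrho$ be the ball of radius $\varrho$ about the origin and $B=B_1$. For small $h\in H^{9/2}(\Sph)$, let $\Gamma_h$ be the radial graph of $1+h$, and let $\Omega_h$ and $\Omega_h^c$ be its interior and exterior. The norm $\|h\|$ is that of $H^{9/2}$. We call $h$ \emph{admissible} if $\Omega_h$ has volume $4\pi/3$ and centroid $0$. Admissible functions form a smooth manifold near $0$ and satisfy
\begin{equation}\label{eq:adm}
\int h=O(\|h\|^2),\qquad \int\bigl(h+\tfrac32h^2\bigr)\omega=O(\|h\|^3).
\end{equation}

Fix a bounded, $\mathrm O(3)$-equivariant extension operator $\mathrm{Ext}\colon H^{9/2}(\Sph)\to H^5_0(B_2)$ and put $\Phi_h=\mathrm{id}+\mathrm{Ext}(h\omega)$. Pressures and tractions are pulled back by composition with $\Phi_h$. Velocities and their boundary values are pulled back by the Piola transform $u\mapsto(\det D\Phi_h)(D\Phi_h)^{-1}u\circ\Phi_h$, which preserves solenoidality and fluxes. We use the same letter for a field and its pull-back, and norms refer to the pull-back. Since $H^2$ is an algebra, the pulled-back differential and boundary operators are smooth functions of $h\in H^{9/2}$, of the velocities in $H^4$ and of the pressures in $H^3$, on bounded regions. Solutions of this regularity are classical.

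We use two standard facts about the Stokes equations \cite{GalB,BF}. The Dirichlet problem outside $B$, with a compactly supported force in $H^2$ and boundary values in $H^{7/2}$, has a unique decaying solution, which lies in $H^4\times H^3$ on bounded sets. The problem in $B$ with a force in $H^2$ and a traction in $H^{5/2}$ is solvable in $H^4\times H^3$ if and only if the total force and torque vanish, and its solution is unique up to a rigid motion.

\subsection{Some identities}

Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$, and let $\nS$ be the gradient on $\Sph$. The operator $L_b=(b\times\omega)\cdot\nS$ is skew-adjoint and commutes with $\Pi_\ell$, and $L_b(a\cdot\omega)=(a\times b)\cdot\omega$. If $\phi$ has degree $\ell$, then $z\phi$ has degrees $\ell\pm1$, and
\begin{equation}\label{eq:rec}
\nS z\cdot\nS\phi=-\ell\,\Pi_{\ell+1}(z\phi)+(\ell+1)\Pi_{\ell-1}(z\phi).
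\end{equation}
For a symmetric traceless matrix $A$ put $h_A=\omega\cdot A\omega$. The fourth and sixth moments of $\Sph$ give
\begin{align}
\int h_A\,(a\cdot\omega)(b\cdot\omega)&=\frac{8\pi}{15}Aa\cdot b,\label{eq:mom4}\\
\int\Pi_3(h_A\,a\cdot\omega)\,\Pi_3(h_{A'}\,b\cdot\omega)&=\frac{8\pi}{525}\bigl(5(A:A')\,a\cdot b+10Ab\cdot A'a-4Aa\cdot A'b\bigr).\label{eq:mom6}
\end{align}

Write $y=r\omega$. We call $\nS\phi$ \emph{poloidal} and $\omega\times\nS\phi$ \emph{toroidal} of degree $\ell$. By Lamb's solution \cite{HB}, the exterior Stokes flows with these boundary values are
\begin{equation}\label{eq:lamb}
\begin{gathered}
\tfrac12\ell(\ell+1)(r^{-\ell}-r^{-\ell-2})\phi\,\omega+\tfrac12\bigl((2-\ell)r^{-\ell}+\ell r^{-\ell-2}\bigr)\nS\phi,\\
r^{-\ell-1}\omega\times\nS\phi .
\end{gathered}
\end{equation}
Their tractions on $\Sph$ are, respectively,
\begin{equation}\label{eq:lambT}
3\ell\phi\,\omega-(2\ell+1)\nS\phi\qquad\text{and}\qquad-(\ell+2)\,\omega\times\nS\phi .
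\end{equation}
Accordingly, let $\Lambda$ multiply poloidal fields of degree $\ell$ by $2\ell+1$ and toroidal fields of degree $\ell$ by $\ell+2$.

The flows with boundary values $e$ and $b\times\omega$ are
\begin{equation}\label{eq:v0}
\begin{gathered}
v^0=e-f_1z\omega-f_2\nS z,\qquad w^0_b=r^{-2}\,b\times\omega,\\
f_1=1-\frac3{2r}+\frac1{2r^3},\qquad f_2=1-\frac3{4r}-\frac1{4r^3}.
\end{gathered}
\end{equation}
Their tractions on $\Sph$ are $-\frac32e$ and $-3b\times\omega$. For all $r$, the tangential part of $2\sD v^0\omega$ is $-\frac32r^{-4}\nS z$, and
\[
2\sD w_b^0=-3r^{-3}\bigl(\omega\otimes(b\times\omega)+(b\times\omega)\otimes\omega\bigr).
\]
If the sphere is replaced by $\Gamma_h$, the first (Eulerian) variations of these two flows are the Stokes flows $v'$ and $w_b'$ with
\begin{equation}\label{eq:vprime}
v'=\tfrac32h\nS z,\qquad w_b'=3h\,b\times\omega\qquad\text{on }\Sph .
\end{equation}
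Calculations with such variations are made for smooth $h$ and extend by density.

\section{The outer flow}\label{sec:outer}

In this section $\fp=(\Rey,U,\beta)\in[0,\infty)\times\R^3\times\R$ is a free small parameter. We study
\begin{equation}\label{eq:outer}
-\Delta v-U\cdot\nabla v+\beta\cZ v+\Rey\,v\cdot\nabla v+\nabla q=0,\qquad\Div v=0 .
\end{equation}

\subsection{The whole space}

For $j\in\{0,\frac34\}$, let $\cY_j$ be the space of vector fields on $\R^3$ with
\[
\|f\|_{\cY_j}=\|f\|_{H^2}+\operatorname*{ess\,sup}_\xi\frac{|\hat f(\xi)|}{1+|\xi|^{-j}}<\infty .
\]
Let $\cX_j$ consist of the solenoidal $v$ with $\hat v=|\xi|^{-2}\hat f$ for some $f\in\cY_j$, with norm $\|f\|_{\cY_j}$. We abbreviate $\cX=\cX_0\subset\cX'=\cX_{3/4}$. By the Hausdorff--Young inequality, every $v\in\cX'$ is bounded, tends to zero at infinity, and satisfies $\nabla v\in L^{5/2}\cap L^\infty$ and $\nabla^2v\in H^2$. If $v\in\cX$, then also $\nabla v\in L^2$ and $v\in L^6$. Let $\mathbb P$ be the Leray projection.

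\begin{lemma}\label{lem:whole}
For all $U,\beta$, all $\zeta\ge0$ and all $f\in\cY_j$, the equation
\[
(\zeta-\Delta-U\cdot\nabla+\beta\cZ)v=\mathbb Pf
\]
has a unique solution $v=\sK_{U,\beta,\zeta}f$ in $\cX_j$, and $\|v\|_{\cX_j}\le\|f\|_{\cY_j}$. With $\sK_0=\sK_{0,0,0}$, the following hold.
\begin{enumerate}[(a)]
\item $\sK_{U,\beta,\zeta}\to\sK_0$ in $\mathcal L(H^2_0(B_2),\cX')$ as $(U,\beta,\zeta)\to0$.
\item $\|(\sK_{U,\beta,0}-\sK_{U',\beta,0})f\|_{\cX'}\le C|U-U'|^{3/4}\|f\|_{\cY_0}$.
\item $\|v\cdot\nabla w\|_{\cY_j}+\|w\cdot\nabla v\|_{\cY_j}\le C\|v\|_{\cX}\|w\|_{\cX_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cZ$ commutes with the Fourier transform and with $\mathbb P$. The group generated by $G=iU\cdot\xi-\beta\cZ$ acts on each sphere $|\xi|=\varrho$ by a rotation and a unimodular factor. It is thus isometric on $L^2$ and on $L^\infty$ of that sphere. Hence $\zeta+\varrho^2-G$ is injective, and its inverse $\int_0^\infty\exp(t(G-\zeta-\varrho^2))\,dt$ has norm at most $(\zeta+\varrho^2)^{-1}$ on both spaces. This proves the first assertion.

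For (a), put $\eta=|U|+|\beta|+\zeta\le1$. The Fourier transform of $-\Delta(\sK_{U,\beta,\zeta}-\sK_0)f$ is $(\zeta+\varrho^2-G)^{-1}\mathbb P(G-\zeta)\hat f$. As $f$ is supported in $B_2$, this is bounded by
\[
C\min\{1,\eta(1+\varrho)\varrho^{-2}\}\|f\|_{H^2}\le C\eta^{3/8}(1+\varrho^{-3/4})\|f\|_{H^2}.
\]
This bound also controls the part $\varrho\le1$ of the $H^2$ norm. The part $\varrho\ge1$ is at most $C\|(G-\zeta)\hat f\|_{L^2}\le C\eta\|f\|_{H^2}$.

For (b), the resolvent identity bounds the difference of the two operators on each sphere by
\[
\min\{2\varrho^{-2},|U-U'|\varrho^{-3}\}\le2|U-U'|^{3/4}\varrho^{-11/4}.
\]
Since $\varrho^{-3/4}$ is locally square integrable, both parts of the norm are controlled.

For (c), write the products in divergence form and use $|\xi|^{-2}*|\xi|^{-2-j}=C|\xi|^{-1-j}$. The $H^2$ bound follows from H\"older's inequality and the embeddings above.
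\end{proof}

\subsection{The exterior Dirichlet problem}

\begin{proposition}\label{prop:outer}
Let $\sg$ range over a bounded set of flux-free fields in $H^{7/2}(\Sph)$. For small $h$ and $\fp$, equation \eqref{eq:outer} has a solution $v=\bv_\fp(h,\sg)$ in $\Omega_h^c$ with boundary values $\sg$. It is the restriction of an element of $\cX$, and $(v,q)$ is uniformly bounded in $\cX\times H^3$. Let $\bt_\fp(h,\sg)=T(v,q)n$ be its traction.
\begin{enumerate}[(i)]
\item The map $(h,\sg)\mapsto(\bv_\fp,\bt_\fp)\in\cX'\times H^{5/2}(\Sph)$ is smooth. As $\fp\to0$, it converges uniformly in $C^1$ to the Stokes solution $(\bv_0,\bt_0)$. The traction is continuous in $\fp$.
\item In the same norm, $(\bv_\fp,\bt_\fp)$ is uniformly $\frac34$-H\"older continuous in $U$.
\item For $\beta=0$ the construction is $\mathrm O(3)$-equivariant. If $|a|\le2$ and $\fp=(\Rey,\Rey\,ae,\beta)$, then $\bv_\fp(0,ae)$ is axisymmetric, and
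\[
\bt_\fp(0,ae)=-\tfrac32\hat a\,e+\Rey\,t_* .
\]
Here $\hat a-a\to0$ as $\Rey\to0$, and $t_*$ is axisymmetric and bounded in $H^{5/2}$ by an absolute constant.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Part 1.} Let $f$ lie in a bounded subset of $H^2_0(B_2)$. By Lemma~\ref{lem:whole} and the contraction principle, the equation
\begin{equation}\label{eq:fix1}
v=\sK_{U,\beta,0}(f-\Rey\,v\cdot\nabla v)
\end{equation}
has a unique solution $v=\cV_\fp f$ in a fixed ball of $\cX$. It solves \eqref{eq:outer} in $\R^3$ with right-hand side $f$ and pressure $q=\Delta^{-1}\Div(f-\Rey\,v\cdot\nabla v)\in H^3$. It is smooth in $f$, and $\cV_\fp-\sK_{U,\beta,0}=O(\Rey)$ in $C^1$. By (a), $\cV_\fp\to\sK_0$ in $C^1$ with values in $\cX'$. Subtracting the equations for $U$ and $U'$ and using (b) and (c), we see that $\cV_\fp f\in\cX'$ is $\frac34$-H\"older in $U$. The same statements follow for $q\in H^3(B_2)$.

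Suppose that $\fp_i\to\fp$. Every weak limit point of $\cV_{\fp_i}f$ lies in the same ball and solves the same differential equation as $\cV_\fp f$. By the uniqueness in Lemma~\ref{lem:whole} it solves \eqref{eq:fix1}, so it equals $\cV_\fp f$. By interior regularity, $\cV_{\fp_i}f-\sK_0f$ and its pressure are bounded in $H^5(B_2)\times H^4(B_2)$. Hence $(v,q)\in H^4(B_2)\times H^3(B_2)$ is continuous in $\fp$.

\textbf{Part 2.} Consider pairs $\mathbf x=(f^{\rm ext},\sg_1)$, where $f^{\rm ext}\in H^2(B^c)$ vanishes outside $B_2$ and $\sg_1\in H^{7/2}(\Sph)$ is flux-free. Solve the Stokes problem in $B^c$ with these data. Extend the solution linearly into $B$, as a solenoidal $H^4$ field and an $H^3$ pressure. Apply the Stokes operator, and average the resulting linear map over $\mathrm O(3)$. This yields a bounded equivariant operator $\cE$ into $H^2_0(B_2)$ with
\[
\cE\mathbf x=f^{\rm ext}\ \text{ in }B^c,\qquad \sK_0\cE\mathbf x=\sg_1\ \text{ on }\Sph .
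\]
The pull-back of \eqref{eq:outer} to $B^c$ is the same equation with a right-hand side $\mathcal W(h,\fp,v,q)\in H^2(B^c)$. This term vanishes outside $B_2$, depends smoothly on $h$, $\fp$ and the restriction of $(v,q)$ to $B_2$, and is zero for $h=0$. With $v=\cV_\fp\cE\mathbf x$, it therefore suffices to solve
\begin{equation}\label{eq:fix2}
\mathbf x=\bigl(\mathcal W(h,\fp,v,q),\ \sg-(v-\sK_0\cE\mathbf x)|_{\Sph}\bigr).
\end{equation}
By Part 1, the right-hand side is a uniform contraction on a fixed ball when $h$ and $\fp$ are small. It converges in $C^1$ as $\fp\to0$, is continuous in $\fp$, and is $\frac34$-H\"older in $U$. The fixed point inherits these properties, which gives (i) and (ii). Equivariance follows from uniqueness.

\textbf{Part 3.} In (iii), the solution for $\beta=0$ is axisymmetric. Thus $\cZ v=0$, and it is the solution for every $\beta$. Since $h=0$, the force $f=\cE\mathbf x$ vanishes outside $B$. The field $\tilde v=v-\sK_0f$ solves the Stokes equations in $\R^3$ with right-hand side $\Rey\,(ae-v)\cdot\nabla v$, which is $O(\Rey)$ in $H^2(\R^3)$. Let $\tilde q$ be its pressure. Then $\nabla^2\tilde v$ and $\nabla\tilde q$ are $O(\Rey)$ in $H^2$. By Sobolev's inequality, $\nabla\tilde v$ and $\tilde q$ are $O(\Rey)$ in $L^6$. Hence $(\tilde v-\tilde v(0),\tilde q)=O(\Rey)$ in $H^4(B_2)\times H^3(B_2)$.

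By symmetry and Part 1, $\tilde v(0)=(a-\hat a)e$ with $a-\hat a\to0$. Outside $B$, the field $\sK_0f$ is the Stokes flow with boundary values $ae-\tilde v=\hat ae+O(\Rey)$. Adding the two tractions proves (iii).
\end{proof}

\section{Shape calculus}

\subsection{Coupling of translation and rotation}

For a rigid motion $a$, let $v^h_a$ be the Stokes flow in $\Omega_h^c$ which equals $a$ on $\Gamma_h$. We omit the pressure from the notation for the stress of a Stokes flow. The resistance form
\[
R_h(a,a')=\int_{\Omega_h^c}2\sD v_a^h:\sD v_{a'}^h=-\int_{\Gamma_h}T(v_a^h)n\cdot a'
\]
is smooth in $h$. For $b\in\R^3$, define the quadratic form
\[
Q_b(h)=\frac92\int(\Lambda-4)(h\nS z)\cdot(h\,b\times\omega).
\]

\begin{lemma}\label{lem:Q}
For admissible $h$ and $a,b\in\R^3$, one has $R_h(a,b\times y)=O(\|h\|^2)$ and
\begin{align}
R_h(e,a)&=6\pi\,e\cdot a-\frac94\int hz\,(a\cdot\omega)+O(\|h\|^2),\label{eq:lift}\\
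R_h(e,b\times y)&=Q_b(h)+O(\|h\|^3).\label{eq:coupling}
\end{align}
The form $Q_b$ couples only even with odd degrees. The forms $Q_{e_1}$ and $Q_{e_3}$ vanish on functions that are even in $\omega_2$. If $h_2$ and $h_3$ have degrees two and three, then
\begin{equation}\label{eq:Q23}
Q_b(h_2+h_3)=\frac92\int h_3\bigl(L_b(zh_2)+h_2L_bz\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The flows $v^0_a$ extend smoothly to $\R^3\setminus\{0\}$. Put $\tilde v_a=v_a^h-v_a^0$ and
\[
\Theta=\int\!\!\int_1^{1+h}2\sD v^0_a:\sD v^0_{a'}\,r^2\,dr .
\]
Since $v^0_{a'}-a'$ vanishes on $\Sph$, the divergence theorem gives
\[
\int_{\Omega_h^c}2\sD v^0_a:\sD\tilde v_{a'}=\int_{\Gamma_h}T(v_a^0)n\cdot(v^0_{a'}-a')=\Theta .
\]
The same holds with $a$ and $a'$ exchanged. The integral of $2\sD v_a^0:\sD v_{a'}^0$ over $\Omega_h^c$ equals $R_0(a,a')-\Theta$. Therefore
\[
R_h(a,a')=R_0(a,a')+\Theta+\int_{\Omega_h^c}2\sD\tilde v_a:\sD\tilde v_{a'} .
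\]
The last term is $O(\|h\|^2)$. For the two translations $e$ and $a$, we have $\Theta=\frac94\int h\,(e\cdot a-z\,a\cdot\omega)+O(\|h\|^2)$, which gives \eqref{eq:lift}.

For the pair $e$ and $b\times y$, the integrand of $\Theta$ is $\frac92r^{-5}L_bz$. By \eqref{eq:adm},
\[
\Theta=\frac92\int\bigl(h-\tfrac52h^2\bigr)L_bz+O(\|h\|^3)=-18\int h^2L_bz+O(\|h\|^3).
\]
By \eqref{eq:vprime} and \eqref{eq:lambT}, the last term is $\frac92\int\Lambda(h\nS z)\cdot(h\,b\times\omega)+O(\|h\|^3)$. Since $R_0(e,b\times y)=0$, this proves \eqref{eq:coupling}. Replacing $e$ by any unit vector gives $R_h(a,b\times y)=O(\|h\|^2)$. The two vanishing properties follow from the substitutions $\omega\mapsto-\omega$ and $\omega_2\mapsto-\omega_2$.

It remains to prove \eqref{eq:Q23}. The fields $h_3\nS z$ and $h_2\,b\times\omega$ have in common only poloidal components of degree two and toroidal components of degree three. On both, $\Lambda-4=1$. Their pairing is therefore $\int h_2h_3L_bz$.

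The fields $h_2\nS z$ and $h_3\,b\times\omega$ have in common toroidal components of degree two, where $\Lambda-4=0$, and poloidal components of degree three, where $\Lambda-4=3$. By \eqref{eq:rec}, the degree-three parts of their surface divergences are $-4\Pi_3(zh_2)$ and $L_bh_3$. Their pairing is therefore $\frac3{12}\int(-4zh_2)L_bh_3=\int h_3L_b(zh_2)$.
\end{proof}

\subsection{The reciprocal identity}

For $b\in\R^3$, let $w_b=w_b^h$ be the Stokes flow in $\Omega_h^c$ with boundary values $b\times y-a_b$, where $a_b=a_b(h)\in\R^3$ is chosen so that $\int_{\Gamma_h}T(w_b)n=0$. For admissible $h$, Lemma~\ref{lem:Q} gives
\begin{equation}\label{eq:ab}
a_b=O(\|h\|^2),\qquad 6\pi\,e\cdot a_b=Q_b(h)+O(\|h\|^3).
\end{equation}
By Section~\ref{sec:outer}, $w_b=\sK_0f$, where $f\in H^2_0(B_2)$ is smooth in $h$. Since there is no net force, $f$ has mean zero. Hence $|y|^2w_b$ and $|y|^3T(w_b)$ are bounded and depend smoothly on $h$ in the supremum norm.

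Let $v\in L^6(\Omega_h^c)$ be solenoidal with $T(v,q)\in H^1$. The force and the torque on the drop are
\[
F=\int_{\Gamma_h}T(v,q)n,\qquad N=\int_{\Gamma_h}y\times T(v,q)n .
\]
Two integrations by parts give
\begin{equation}\label{eq:recip}
N\cdot b=F\cdot a_b+\int_{\Gamma_h}T(w_b)n\cdot v-\int_{\Omega_h^c}\Div T(v,q)\cdot w_b .
\end{equation}

\subsection{The inertial torque}

Since $w_b\in L^{5/3}$, the expression
\[
J_b(h,v,V)=\int_{\Omega_h^c}\bigl((v-V)\cdot\nabla v\bigr)\cdot w_b^h
\]
is a smooth function of small $h$, of $v\in\cX'$ and of $V\in\R^3$. We put $J^0_b(h,V)=J_b(h,\bv_0(h,V),V)$. By symmetry, $J^0_b(0,V)=0$.

\begin{lemma}\label{lem:I}
If $\Pi_0h=\Pi_1h=0$, then
\[
I_b(h):=D_hJ_b^0(0,e)h=\frac{87}{32}\int hz\,L_bz .
\]
\end{lemma}

\begin{proof}
Put $K=\int hzL_bz$ and $\bar v=v^0-e$. Since $\bar v=0$ on $\Sph$, the motion of the boundary does not contribute. Also $Da_b(0)h=0$. Thus $I_b(h)=I'+I''$, where, with the fields from \eqref{eq:vprime},
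\[
I'=\int_{B^c}(\bar v\cdot\nabla v'+v'\cdot\nabla\bar v)\cdot w_b^0,\qquad
I''=\int_{B^c}(\bar v\cdot\nabla\bar v)\cdot w_b' .
\]
Integration by parts gives
\[
I'=-\int_{B^c}2\sD w_b^0:(\bar v\otimes v')=-3\int_{B^c}r^{-3}\bigl(f_1\,z(b\times\omega)\cdot v'+f_2\,(L_bz)\,\omega\cdot v'\bigr).
\]
The field $z\,b\times\omega$ consists of a poloidal part of degree one and a toroidal part of degree two. The poloidal part of degree one of $\frac32h\nS z$ is $\nS\phi$ with $\phi=-\frac34\Pi_1(zh)$. Its pairing with $z\,b\times\omega$ is $-\int\phi L_bz=\frac34K$. The full pairing is $\frac32K$, so the toroidal part also contributes $\frac34K$. By \eqref{eq:lamb}, on the sphere of radius $r$,
\[
\int z(b\times\omega)\cdot v'=\tfrac34K\bigl(\tfrac12r^{-1}+\tfrac32r^{-3}\bigr),\qquad
\int(L_bz)\,\omega\cdot v'=-\tfrac34K(r^{-1}-r^{-3}).
\]
The integrals over $(1,\infty)$ of $f_1r^{-2}$, $f_1r^{-4}$, $f_2r^{-2}$ and $f_2r^{-4}$ are $\frac38$, $\frac1{24}$, $\frac9{16}$ and $\frac5{48}$. Hence
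\[
I'=-\tfrac94K\bigl(\tfrac3{16}+\tfrac1{16}-\tfrac9{16}+\tfrac5{48}\bigr)=\tfrac{15}{32}K .
\]

Next, $\operatorname{curl}\bar v=\frac32r^{-2}e\times\omega$. With $\phi_2=z^2-\frac13$ this gives
\[
\bar v\cdot\nabla\bar v=\tfrac12\nabla|\bar v|^2+\tfrac32r^{-2}\bigl(f_2(\phi_2-\tfrac23)\omega+\tfrac12f_1\nS\phi_2\bigr).
\]
The gradient and the spherically symmetric term do not contribute to $I''$, because $w_b'$ is solenoidal, tangent to $\Sph$ and $O(r^{-2})$. The poloidal part of degree two of $3h\,b\times\omega$ is $\nS\phi$ with $\phi=-\frac12L_b\Pi_2h$, and $\int\phi\,\phi_2=K$. By \eqref{eq:lamb},
\[
I''=\tfrac32K\int_1^\infty\bigl(3f_2(r^{-2}-r^{-4})+3f_1r^{-4}\bigr)dr=\tfrac94K .
\]
Finally, $\frac{15}{32}+\frac94=\frac{87}{32}$.
\end{proof}

By \eqref{eq:mom4}, $I_b(h_A)=\frac{29\pi}{20}Ae\cdot(e\times b)$. This agrees with the torque on a spheroid of small eccentricity in \cite{Cox}.

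\section{Linear analysis at the round sphere}

\subsection{The modified problem}

We change \eqref{eq:steady} in two ways. First, we prescribe the spin $k$ through \eqref{eq:spin} and add a force $\lambda\times y$, with unknown $\lambda\in\R^3$, to the right-hand side of the inner equation. Second, we take as outer flow
\[
v=\bv_\fp(h,V+mu),\qquad \fp=(\Rey,\Rey\,\widetilde V,\beta),
\]
where $\widetilde V$ is a parameter with $|\widetilde V-e|\le1$.

We write the result as $\cF_\eps(\cU)=0$. The unknown is
\[
\cU=(h,u,p,V,\lambda)\in H^{9/2}(\Sph)\times H^4(B)\times H^3(B)\times\R^3\times\R^3,\qquad\Div u=0 .
\]
The components of $\cF_\eps$ are the inner momentum equation in $H^2(B)$, the stress condition in $H^{5/2}(\Sph)$, the kinematic condition, and the seven scalar constraints on volume, centroid and spin. The kinematic condition is multiplied by the area element, so that it lies in the mean-free part of $H^{7/2}(\Sph)$.

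Test the inner equation with rigid motions. The kinematic condition and the constraint on the centroid imply $\int_\Omega u=0$, and surface tension exerts no net force or torque. We obtain
\begin{equation}\label{eq:balance}
\frac{4\pi}3\chi\,e\times V=6\pi e+F,\qquad
\frac{4\pi}{15}m\chi\,e\times k=N+\int_\Omega y\times(\lambda\times y).
\end{equation}
Hence a zero of $\cF_\eps$ solves \eqref{eq:steady} provided that
\begin{equation}\label{eq:reduced}
\widetilde V=V,\qquad N=\frac{4\pi}{15}m\chi\,e\times k .
\end{equation}

At $\eps=0$ we have $m=\alpha=0$ and $\fp=0$. For every $k$ and $\chi$ there is then the solution $\cU^0=(0,u^0,p^0,e,0)$, where
\[
u^0=u_H+\tfrac12k\times y,\qquad u_H=\tfrac12\bigl((1-2r^2)e+y_3y\bigr),\qquad p^0=-\tfrac12y_3 .
\]
Indeed, $2\sD u^0=y_3I-\frac32(e\otimes y+y\otimes e)$. Thus $\Div T(u^0,p^0)=-\frac92e$, and on $\Sph$ we have $T(u^0,p^0)\omega=-\frac32e$ and $u_H=-\frac12\nS z$.

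\subsection{The linearised operator}

Let $\mathbb L=D\cF_0(\cU^0)$. For use in Section~\ref{sec:instab}, we allow the term $\chi e\times V$ in $\cF_0$ to be replaced by $\mathsf M(V-e)$, where $\mathsf M$ ranges over a bounded set of matrices with $\mathsf Ma\cdot a\ge0$ for all $a$.

For a spherical harmonic $\phi$ of degree $\ell\ge2$, the Stokes flow in $B$ with traction $\phi\,\omega$ is the polynomial field
\begin{align*}
\psi_\phi={}&c_\ell\bigl(\ell(\ell+2)r^{\ell-1}-(\ell^2-1)r^{\ell+1}\bigr)\phi\,\omega\\
&+c_\ell\Bigl((\ell+2)r^{\ell-1}-\frac{(\ell-1)(\ell+3)}{\ell}r^{\ell+1}\Bigr)\nS\phi,
\end{align*}
where $c_\ell=\ell/\bigl(2(\ell-1)(2\ell^2+4\ell+3)\bigr)$. On $\Sph$ it satisfies
\begin{equation}\label{eq:psi}
\psi_\phi=c_\ell\bigl((2\ell+1)\phi\,\omega+\tfrac3\ell\nS\phi\bigr),\qquad \sD\psi_\phi\,\omega=-(\ell-1)c_\ell\,\phi\,\omega .
\end{equation}

We define three operators with values in functions of degree at least two. The operator $\cS$ multiplies degree $\ell$ by $s_\ell=(\ell-1)(\ell+2)(2\ell+1)c_\ell$. This agrees with the earlier values of $s_2$ and $s_3$. The operators $\cA$ and $\cB$ are given by
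\begin{align*}
\int\phi\,\cA h&=\int h\Bigl[\Bigl(\frac{9c_\ell(\ell+2)}{2\ell(\ell+1)}-\frac12\Bigr)\nS z\cdot\nS\phi+\frac32c_\ell(4\ell+5)z\phi\Bigr],\\
\int\phi\,\cB(f,t)&=\int_Bf\cdot\psi_\phi+\int t\cdot\psi_\phi .
\end{align*}
Thus $\cB(f,t)$ is the part of degree at least two of the normal velocity produced by a force $f$ and a traction $t$. It is bounded from $H^2\times H^{5/2}$ to $H^{7/2}$. The operator $\cS$ is an isomorphism from $H^{9/2}$ to $H^{7/2}$ on degrees at least two. By \eqref{eq:rec}, $\cA$ is bounded between these spaces and changes the degree by $\pm1$. Since $c_3=\frac1{44}$,
\begin{equation}\label{eq:A23}
\Pi_3\cA h_2=\bigl(\tfrac{15}{88}-2+\tfrac{51}{88}\bigr)\Pi_3(zh_2)=-\tfrac54\Pi_3(zh_2)\qquad\text{if }h_2=\Pi_2h_2 .
\end{equation}

\begin{lemma}\label{lem:L}
For small $\delta_0$, the operator $\mathbb L$ is an isomorphism. Consider the linearised problem with an additional body force $f$, an additional outer traction $t$, and a term $d$ added to $u\cdot n$ in the kinematic condition. Let the data for volume and centroid be zero and the datum for the spin be arbitrary. Then $\Pi_0h=\Pi_1h=0$ and
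\begin{equation}\label{eq:shape}
\bigl(\delta^{-1}\cS+\tfrac12L_k-\cA\bigr)h=\cB(f,t)+d .
\end{equation}
\end{lemma}

\begin{proof}
We first derive \eqref{eq:shape}. For $\psi=\psi_\phi$, the inner equation and the stress condition give
\begin{align*}
\int_{\Omega_h}2\sD u:\sD\psi={}&\int_{\Omega_h}\bigl(\tfrac92e-\mathsf M(V-e)+\lambda\times y+f\bigr)\cdot\psi\\
&+\int_{\Gamma_h}\bigl(T(v)n+t-\delta^{-1}(H-2)n\bigr)\cdot\psi .
\end{align*}
We linearise this identity, denote the Eulerian variation of $u$ by $u'$, and use \eqref{eq:psi}. The left-hand side gives
\[
\int\phi\,u'\cdot\omega+3(\ell-1)c_\ell\int hz\phi .
\]
The variations of $V$ and $\lambda$ produce forces of degree one, which are orthogonal to $\psi$. The weight gives
\[
\tfrac92c_\ell\int h\bigl((2\ell+1)z\phi+\tfrac3\ell\nS z\cdot\nS\phi\bigr).
\]
The curvature has the variation $-(\Delta_{\Sph}+2)h$ and gives $-\delta^{-1}\int\phi\,\cS h$. Moving the surface through the field $v^0$ gives $\int2h\,\sD v^0:\sD\psi$. This vanishes, because on $\Sph$ the tensor $\sD v^0$ has only mixed radial--tangential entries and $\sD\psi$ has none. By \eqref{eq:vprime} and \eqref{eq:lambT}, the variation $v'$ gives
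\[
\int T(v')\omega\cdot\psi=-\frac{9c_\ell(2\ell+1)}{2\ell(\ell+1)}\int h\,\nS z\cdot\nS\phi .
\]
The linearised kinematic condition is $u'\cdot\omega-\Div_{\Sph}(hu^0)+d=0$, where $u^0=\frac12(k\times\omega-\nS z)$ on $\Sph$. Eliminating $u'\cdot\omega$ gives \eqref{eq:shape}.

Now consider general data. The constraints on volume and centroid determine $\Pi_0h$ and $\Pi_1h$, and we move these to the right-hand side. Given the rest of $h$, the two solvability conditions of the traction problem in $B$ determine the variations of $V$ and $\lambda$, since $6\pi I+\frac{4\pi}3\mathsf M$ is invertible. The velocity is then unique up to a rigid motion. This is fixed by the spin and by the degree-one part of the kinematic condition. What remains is an equation of the form \eqref{eq:shape}. Its operator is invertible from $H^{9/2}$ to $H^{7/2}$ by a Neumann series, if $\delta_0$ is small in terms of $M$.
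\end{proof}

\begin{lemma}\label{lem:forcing}
Let $h^0=\Pi_2\bigl(z^2-(k\cdot\omega)^2\bigr)$. Then $\cB(-u^0\cdot\nabla u^0,0)=\frac{s_2}{32}h^0$.
\end{lemma}

\begin{proof}
The terms of $u^0\cdot\nabla u^0$ that are linear in $k$ are bilinear and rotation-equivariant in $(e,k)$. They therefore do not contribute to degrees $\ell\ge3$. They are even in $y$, while $\psi_\phi$ is odd for $\ell=2$, so they do not contribute at all. The remaining terms are the gradient of
\[
\tfrac12|u_H|^2+\tfrac58(1-r^2)|e\times y|^2-\tfrac18|k\times y|^2 .
\]
On $\Sph$ this function equals $-\frac18h^0$ plus a constant. The claim follows from \eqref{eq:psi} and $5c_2=s_2/4$.
\end{proof}

\section{Lyapunov--Schmidt reduction}

Let $f_*$ be an axisymmetric function of degree at least two, bounded in $H^{7/2}$ by an absolute constant. It will represent the deformation caused by the outer inertia, whose value we do not need. Define $\sh=\sh(k)$ and $\cN=\cN(k)\in\R^3$ by
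\begin{gather}
\bigl(\delta^{-1}\cS+\tfrac12L_k-\cA\bigr)\sh=\frac{s_2}{32}h^0+\bar rf_*,\label{eq:sh}\\
\cN\cdot b=-Q_b(\sh)-\bar rI_b(\sh)-4\pi\bar m\,k\cdot b .\label{eq:cN}
\end{gather}
For fixed $f_*$, both maps are smooth in $k$ and equivariant under rotations about $e$.

\begin{proposition}\label{prop:red}
For small $\eps$, the equation $\cF_\eps(\cU)=0$ has a unique solution near $\cU^0$. It depends continuously on $(k,\chi,\widetilde V)$ and tends to $\cU^0$ as $\eps\to0$. Whenever $\widetilde V=V$, there is an $f_*$ as above such that
\begin{gather}
h=\eps\,\sh(k)+o(\eps),\qquad N=\eps^2\cN(k)+o(\eps^2),\label{eq:exp}\\
V_\perp+\tfrac29\chi\,e\times V_\perp=\frac{3\eps}{8\pi}\int\sh\,z\,\omega_\perp+o(\eps).\label{eq:Vperp}
\end{gather}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:outer}(i), $\cF_\eps\to\cF_0$ in $C^1$ near $\cU^0$, and $\cF_\eps$ is continuous in the parameters. The first assertions follow from Lemma~\ref{lem:L} and the contraction principle. Assume now that $\widetilde V=V$.

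\textbf{Part 1: the shape.} Put $a=V\cdot e$, $\fp_a=(\Rey,\Rey\,ae,\beta)$ and $\tau=\eps+\|h\|+|V_\perp|$. Then $\tau\to0$. By Proposition~\ref{prop:outer}(ii), replacing $\fp$ by $\fp_a$ changes the outer solution by $O((\Rey|V_\perp|)^{3/4})=O(\tau^{3/2})$. Part (i) of that proposition then gives, in $\cX'\times H^{5/2}$,
\begin{equation}\label{eq:compare}
\begin{aligned}
&(\bv_\fp,\bt_\fp)(h,V+mu)-(\bv_{\fp_a},\bt_{\fp_a})(0,ae)\\
&\qquad=(\bv_0,\bt_0)(h,V)-(\bv_0,\bt_0)(0,ae)+o(\tau).
\end{aligned}
\end{equation}
Take $\hat a$ and $t_*$ from part (iii) and set $\hat V=V_\perp+\hat ae$. Since $\bt_0$ is linear in the boundary values and $\hat a-a=o(1)$,
\begin{equation}\label{eq:traction}
\bt_\fp(h,V+mu)=\bt_0(h,\hat V)+\Rey\,t_*+o(\tau).
\end{equation}
Moreover, $e\times\hat V=e\times V$. Thus $\hat\cU=(h,u,p,\hat V,\lambda)$ solves the problem for $\eps=0$ with the additional data
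\[
f=-\eps\,u^0\cdot\nabla u^0+o(\eps),\qquad t=\eps\bar r\,t_*+o(\tau),\qquad d=O(|\alpha|\|h\|)=o(\eps).
\]
As $\hat\cU\to\cU^0$ and $\mathbb L$ is invertible, $\|\hat\cU-\cU^0\|\le C\eps+o(\tau)$. Hence $\tau=O(\eps)$. Lemmas~\ref{lem:L} and~\ref{lem:forcing} now give $h=\eps\sh+o(\eps)$ with $f_*=\cB(0,t_*)$.

The traction $t_*$ exerts no horizontal force. Therefore \eqref{eq:Vperp} follows from \eqref{eq:traction}, \eqref{eq:lift} and the force balance in \eqref{eq:balance}.

\textbf{Part 2: the torque.} We evaluate the terms in \eqref{eq:recip}. Since $F=-6\pi e+o(1)$, \eqref{eq:ab} gives
\[
F\cdot a_b=-\eps^2Q_b(\sh)+o(\eps^2).
\]
Since $w_b$ exerts no net force,
\[
\int_{\Gamma_h}T(w_b)n\cdot v=m\int_{\Gamma_h}T(w_b)n\cdot u=-4\pi m\,k\cdot b+o(\eps^2).
\]
The volume integral in \eqref{eq:recip} is $\Rey\,J_b(h,v,V)+\int_{\Omega_h^c}\beta\cZ v\cdot w_b$. Note that $\beta\cZ v\in L^2$ by the equation.

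By axisymmetry, $J_b$ vanishes at $(0,\bv_{\fp_a}(0,ae),ae)$ and at $(0,\bv_0(0,ae),ae)$. Both points tend to $(0,v^0,e)$. We expand $J_b$ to first order about them and use \eqref{eq:compare} to compare the increments, which are $O(\eps)$. This gives
\[
J_b(h,v,V)=J_b^0(h,V)+o(\eps)=\eps I_b(\sh)+o(\eps).
\]

For the rotational term, let $\vartheta$ be a cut-off function which equals one on $B_L$, is supported in $B_{2L}$ and satisfies $|\nabla\vartheta|\le C/L$. By Hardy's inequality,
\[
\Bigl|\int_{\Omega_h^c}\vartheta\,\beta\cZ v\cdot w_b\Bigr|\le C|\beta|\,\|\nabla v\|_{L^2}\,\bigl\||y|w_b\bigr\|_{L^2(B_{2L}\setminus\Omega_h)}\le C|\beta|L^{1/2}.
\]
In the remaining part we substitute $\beta\cZ v=\Div T(v,q)-\Rey\,(v-V)\cdot\nabla v$ and integrate the first term by parts. Since $T(v,q)$ and $\nabla v$ are bounded in $L^2$, this part is at most $C(L^{-3/2}+\Rey\,L^{-1/2})$. With $L=\eps^{-3}$, the rotational term is $O(\eps^{5/2})$. This proves \eqref{eq:exp}.
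\end{proof}

\section{Vertical, oblique and helical falls}

\subsection{Asymptotics of the reduced torque}

\begin{lemma}\label{lem:torque}
Let $k=(k_1,0,k_3)$, $X=k_1^2$ and $Y=k_3^2$. Then
\begin{align*}
\cN_1&=c_0\delta^4\bigl[k_1(\kappa-\gamma-P(X,Y))+O(\delta)\bigr],\\
\cN_2&=-\tfrac12c_0\delta^3\bigl[k_1k_3\bigl(4s_2\kappa+s_3(X+Y-1)\bigr)+O(\delta)\bigr],\\
\cN_3&=c_0\delta^4\bigl[k_3(E(X,Y)-\gamma)+O(\delta)\bigr].
\end{align*}
Moreover, $\sh=\frac\delta{32}(h^0+O(\delta))$ in $H^{9/2}$, and
\begin{equation}\label{eq:liftexp}
\frac3{8\pi}\int\sh\,z\,\omega_\perp=-\frac{\delta}{160}\Bigl(k_1k_3\,e_1+\frac{\delta k_1}{2s_2}e_2+O(\delta^2)\Bigr).
\end{equation}
The remainders are uniform in $f_*$ and hold in $C^1$ with respect to $(k_1,k_3)$.
\end{lemma}

\begin{proof}
We solve \eqref{eq:sh} by its Neumann series, which may be differentiated termwise in $k$. Recall that $\bar r=O(\delta^2)$ and that $\cA$ changes the degree by $\pm1$. With \eqref{eq:A23} we obtain
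\begin{gather*}
32\,\delta^{-1}\sh=h_2+h_3+\delta^2(h_{\rm ev}+h_{\rm ax})+O(\delta^3),\\
h_2=h^0-\frac{\delta}{2s_2}L_kh^0,\qquad
h_3=-\frac{5\delta}{4s_3}\Bigl(\eta-\frac{\delta}{2s_3}L_k\eta\Bigr),\qquad \eta=\Pi_3(zh_2).
\end{gather*}
Here $h_{\rm ev}$ has even degrees, $h_{\rm ax}$ is axisymmetric, and both are bounded. Since $L_kh^0=2k_1z\omega_2$, we have $h_2=h_A$ with
\[
A=e\otimes e-k\otimes k+\frac{X+Y-1}3I-\frac{\delta k_1}{2s_2}(e\otimes e_2+e_2\otimes e).
\]
Now \eqref{eq:mom4} gives \eqref{eq:liftexp}. Together with Lemma~\ref{lem:I} and \eqref{eq:scaling}, it also gives
\begin{equation}\label{eq:Iexp}
\begin{aligned}
\bar rI_b(\sh)&=2s_2c_0\kappa\delta^3\,Ae\cdot(e\times b)+O(\delta^5)\\
&=c_0\kappa\delta^3\bigl(-\delta k_1b_1+2s_2k_1k_3b_2\bigr)+O(\delta^5).
\end{aligned}
\end{equation}

We turn to $Q_b$. By Lemma~\ref{lem:Q}, $h^0$ does not couple to $h_{\rm ev}$. For $b=e_1,e_3$ it does not couple to $h_{\rm ax}$ either, since both are even in $\omega_2$. Hence $Q_b(32\,\delta^{-1}\sh)$ equals $Q_b(h_2+h_3)$ up to $O(\delta^3)$ for $b=e_1,e_3$, and up to $O(\delta^2)$ for $b=e_2$. By \eqref{eq:Q23} and $\int\eta L_b\eta=0$,
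\[
Q_b(h_2+h_3)=-\frac{3\pi\delta}{35s_3}\Bigl(T'_b-\frac{\delta}{2s_3}T''_b\Bigr),
\]
where
\[
T'_b=\frac{525}{8\pi}\int\eta\,h_2L_bz,\qquad T''_b=\frac{525}{8\pi}\int L_k\eta\,(L_b\eta+h_2L_bz).
\]
By \eqref{eq:mom6}, $T'_b=6A^2e\cdot(e\times b)$. Thus
\[
T'_{e_1}=-\frac{\delta}{s_2}k_1(2X-Y+1),\qquad T'_{e_2}=-2k_1k_3(X+Y-1),\qquad T'_{e_3}=0 .
\]

We need $T_b''$ only at $\delta=0$ and for $b=e_1,e_3$. Put $x=k\cdot\omega$. Modulo functions of degree one, $\eta\equiv z(z^2-x^2)$, and therefore
\begin{gather*}
L_k\eta\equiv k_1\omega_2(3z^2-x^2),\qquad L_{e_3}\eta+h_2L_{e_3}z\equiv2k_1\omega_2zx,\\
L_{e_1}\eta+h_2L_{e_1}z\equiv2\omega_2(2z^2-x^2-k_3zx).
\end{gather*}
If $K$ and $K'$ are symmetric matrices with $Ke_2=K'e_2=0$, then \eqref{eq:mom6}, applied to their traceless parts, gives
\[
\frac{525}{8\pi}\int\Pi_3(\omega_2\,\omega\cdot K\omega)\,\Pi_3(\omega_2\,\omega\cdot K'\omega)=5K:K'-\operatorname{tr}K\operatorname{tr}K' .
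\]
In this sense, the pairings of $3z^2-x^2$ with $z^2$, $x^2$ and $zx$ are
\[
12+|k|^2-5Y,\qquad 15Y-3|k|^2-4|k|^4,\qquad 4k_3(3-|k|^2).
\]
Since $|k|^2=X+Y$, it follows that, up to $O(\delta)$,
\[
T''_{e_1}=8k_1\bigl((X+Y)(X+2Y)+\tfrac54X-8Y+6\bigr),\qquad T''_{e_3}=-8k_3E(X,Y).
\]
Finally, $c_0=32^{-2}\cdot12\pi/(35s_3^2)$. Hence
\begin{gather*}
Q_{e_1}(\sh)=c_0\delta^4k_1P+O(\delta^5),\qquad Q_{e_3}(\sh)=-c_0\delta^4k_3E+O(\delta^5),\\
Q_{e_2}(\sh)=\tfrac12c_0s_3\delta^3k_1k_3(X+Y-1)+O(\delta^4).
\end{gather*}
Insert these formulas, \eqref{eq:Iexp} and $4\pi\bar m=c_0\gamma\delta^4$ into \eqref{eq:cN}.
\end{proof}

\begin{lemma}\label{lem:alg}
If $\kappa>\kappa_2(\gamma)$, then \eqref{eq:alg} has exactly one solution in $(0,\infty)^2$. It is nondegenerate and satisfies $X+Y>3$.
\end{lemma}

\begin{proof}
In the open quadrant, $E=\gamma$ means $Y=3-X+\gamma/X$ with $0<X<X_\gamma$. Along this curve,
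\[
\gamma+P=\Psi(X):=\frac{2\gamma^2}{X^2}+(4-\theta)\frac\gamma X+\Bigl(\frac{25}4+3\theta\Bigr)X-2\theta .
\]
The function $\Psi$ is strictly convex, tends to $\infty$ as $X\to0$, and satisfies $\Psi(X_\gamma)=\kappa_2<\kappa$. So $\Psi=\kappa$ has exactly one root in $(0,X_\gamma)$, and $\Psi'<0$ there. The Jacobian determinant of $(P,E)$ at this point is $X\Psi'(X)\neq0$.
\end{proof}

For example, $\gamma=4$ and $\kappa=\frac{217}4-3\theta$ give $(X_*,Y_*)=(1,6)$.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We have to solve \eqref{eq:reduced}. Consider first the helical case. Take $k=(k_1,0,k_3)$, put $\bar\chi=\delta\chi$, and define
\[
G(k_1,k_3,\bar\chi,\widetilde V)=\frac{(N_1,N_3,\delta N_2)}{c_0\eps^2\delta^4}-\Bigl(0,0,\frac{\gamma}{15}k_1\bar\chi\Bigr).
\]
This map is continuous, and \eqref{eq:reduced} reads $(G,\widetilde V-V)=0$. Let
\[
G^0=\Bigl(k_1(\kappa-\gamma-P),\ k_3(E-\gamma),\ -\frac{k_1k_3}2\bigl(4s_2\kappa+s_3(X+Y-1)\bigr)-\frac\gamma{15}k_1\bar\chi\Bigr).
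\]
By Lemma~\ref{lem:alg}, $G^0$ has a nondegenerate zero with $k_1=\sqrt{X_*}$ and $k_3=\sqrt{Y_*}$. Its component $\bar\chi$ is the one stated in the theorem. We choose $M$ so that a unit neighbourhood of this zero is allowed for all relevant $(\kappa,\gamma)\in\mathcal C$, and likewise for the oblique zero below.

By Proposition~\ref{prop:red} and Lemma~\ref{lem:torque}, for small $\eps_0$ we have $|G-G^0|\le C\delta$ wherever $\widetilde V=V$. Here $C$ depends only on $\mathcal C$. Choose a ball $\mathcal O$ of radius $C'\delta$ about the zero of $G^0$ such that $|G^0|>C\delta$ on $\partial\mathcal O$. On $\mathcal O\times\{|\widetilde V-e|<1\}$, consider the linear homotopies
\[
(G,\widetilde V-V)\ \leadsto\ (G^0,\widetilde V-V)\ \leadsto\ (G^0,\widetilde V-e).
\]
Since $V=e+o(1)$, they have no zeros on the boundary. The Brouwer degree of the first map is therefore $\pm1$, and \eqref{eq:reduced} has a solution.

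For the oblique fall, restrict to $\chi=0$, $k=k_1e_1$ and $\widetilde V\cdot e_1=0$. By uniqueness, the solution from Proposition~\ref{prop:red} is invariant under $y_1\mapsto-y_1$. Hence $V\cdot e_1=0$ and $N_2=N_3=0$. Since $\partial_XP(X,0)>0$ for $X\ge0$, the function $k_1(\kappa-\gamma-P(k_1^2,0))$ has the simple zero $\sqrt{X_o}$ when $\kappa>\kappa_1$. The same degree argument applies to the remaining equations.

For the vertical fall, restrict to $\chi=0$, $k=0$ and $\widetilde V\parallel e$. The solution is then axisymmetric, so $N=0$ and $V\parallel e$. The intermediate value theorem solves $\widetilde V=V$.

The formulas for $h$ and $V_\perp$ follow from \eqref{eq:exp}, \eqref{eq:Vperp} and Lemma~\ref{lem:torque}. The errors in $\eps$ are absorbed by decreasing $\eps_0$.
\end{proof}

\section{Instability of the rectilinear falls}\label{sec:instab}

Fix a vertical or an oblique fall $(h,u,p,v,q,V)$ with spin $k$, and fix the function $f_*$ that Proposition~\ref{prop:red} assigns to it. Let $\nu$ range over a compact subset of $(0,\infty)$, and put
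\[
s=m\nu/\eps=O(\eps),\qquad \zeta=\Rey\,ms=\bar r\bar m^2\nu\,\eps^4 .
\]
We linearise the pull-back of \eqref{eq:evol} and replace $\partial_t$ by $s$. In this section, primes denote variations of the pulled-back unknowns. As before, we add a force $\lambda'\times y$ to the inner equation and prescribe the variation $k'$ of the spin. A solution with $k'\ne0$ and $\lambda'=0$ is a growing mode.

\begin{lemma}\label{lem:mode}
For small $\eps$, this problem has a solution with $(v',q')\in H^4\times H^3$. It is linear in $k'$, continuous in $\nu$, and equivariant under the symmetries of the steady fall. One has $\lambda'=0$ if and only if
\begin{equation}\label{eq:evans}
\mathsf N(\nu)k'=\frac{c_0\gamma\delta^4}{15}\,\nu\,k',
\end{equation}
where $\mathsf N(\nu)=D\cN(k)+o(1)$ is a real matrix. For $|k'|=1$, with $\sh'=D\sh(k)k'$,
\begin{equation}\label{eq:Vmode}
\bigl(1+\tfrac29\nu\bigr)V'_\perp=\frac{3\eps}{8\pi}\int\sh'z\,\omega_\perp+o(\eps).
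\end{equation}
\end{lemma}

\begin{proof}
\textbf{Part 1: the outer problem.} Given $h'$, $V'$ and $u'$, we follow Section~\ref{sec:outer} and seek
\begin{equation}\label{eq:vlin}
v'=\sK_{\Rey V,0,\zeta}\bigl(\cE\mathbf x'-\Rey\,(v\cdot\nabla v'+v'\cdot\nabla v)+\Rey\,V'\cdot\nabla v\bigr).
\end{equation}
The Fourier transform of $V'\cdot\nabla v$ is only bounded by $C|V'||\xi|^{-1}$. However, $|\xi|^2/(\zeta+|\xi|^2)\le\zeta^{-1/8}|\xi|^{1/4}$. The last term in \eqref{eq:vlin} therefore contributes at most
\[
C\Rey\,\zeta^{-1/8}|V'|=O(\eps^{1/2})|V'|
\]
to the norm in $\cX'$.

The equation for $\mathbf x'$ is the linearisation of \eqref{eq:fix2}, with additional terms of size $O(\zeta)$ that come from the time dependence of $\Phi_h$. By Lemma~\ref{lem:whole}(a),(c), this linear system for $(v',\mathbf x')$ converges in operator norm, as $\eps\to0$, to the system which determines the derivative of $\bv_0$ at $(0,e)$. It is thus uniquely solvable. If $t'$ is the variation of the traction, then in $\cX'\times H^{5/2}$
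\begin{equation}\label{eq:vlin2}
(v',t')=D(\bv_0,\bt_0)(0,e)[h',V']+o(\|h'\|+|V'|)+O(m\|u'\|_{H^4}).
\end{equation}
Since $\zeta>0$, \eqref{eq:vlin} gives $v'\in H^4(\R^3)$. The last term in \eqref{eq:vlin} is solenoidal and $v\otimes v'\in L^2$, so $q'\in H^3(\R^3)$.

\textbf{Part 2: the inner problem.} Let $|k'|=1$. Write $u'$ as the pull-back of the rigid rotation $\frac12k'\times y$ of $\Omega_h$ plus a remainder $u''$. By \eqref{eq:vlin2}, the system for $(h',u'',p',V',\lambda')$ has the operator $\mathbb L+o(1)$, with $\mathsf M=\nu I$. A rigid rotation produces no stress. The data are therefore
\[
f=-\eps\,\partial_k(u^0\cdot\nabla u^0)k'+o(\eps),\qquad t=O(m),\qquad d=-\tfrac\eps2L_{k'}\sh+o(\eps),
\]
together with a term $O(\eps)$ in the constraint on the spin. By Lemma~\ref{lem:L} there is a unique solution, and it is $O(\eps)$. Comparing \eqref{eq:shape} with the derivative of \eqref{eq:sh} in $k$ gives $h'=\eps\sh'+o(\eps)$. The linearised force balance is $\frac{4\pi}3\nu V'=F'$. Together with \eqref{eq:vlin2} and \eqref{eq:lift}, it gives \eqref{eq:Vmode}.

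\textbf{Part 3: the torque.} The linearised balance of angular momentum is
\[
\frac{4\pi}{15}m\nu\,k'=N'+\int_{\Omega_h}y\times(\lambda'\times y).
\]
This gives \eqref{eq:evans} with $\mathsf N(\nu)k'=\eps^{-2}N'$. To compute $N'$, note that \eqref{eq:recip} is an identity in $(h,v,q)$. We differentiate it in the direction $(h',v',q')$ and insert the linearised outer equation and boundary condition. The result is
\begin{align*}
N'\cdot b={}&F'\cdot a_b+F\cdot Da_b(h)h'-4\pi m\,k'\cdot b\\
&-\Rey\,DJ_b(h,v,V)[h',v',V']+O(\zeta\|v'\|_{L^2})+o(\eps^2).
\end{align*}
The first term is $O(\eps^3)$. Since $h'$ is tangent to the manifold of admissible shapes, we may differentiate the smooth expansion \eqref{eq:ab}. The second term is thus $-\eps^2DQ_b(\sh)\sh'+o(\eps^2)$. By \eqref{eq:vlin2} and the smoothness of $J_b$,
\[
DJ_b(h,v,V)[h',v',V']=DJ^0_b(0,e)[h',V']+o(\eps)=\eps I_b(\sh')+o(\eps).
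\]
Finally, the Fourier transform of the force in \eqref{eq:vlin} is bounded by $C\eps(1+|\xi|^{-3/4})+C\eps^2|\xi|^{-1}$. Multiplying by $\zeta/(\zeta+|\xi|^2)$ and integrating gives
\[
\zeta\|v'\|_{L^2}\le C(\eps\zeta^{3/8}+\eps^2\zeta^{1/4})=O(\eps^{5/2}).
\]
Hence $N'=\eps^2D\cN(k)k'+o(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Both falls are invariant under $y_1\mapsto-y_1$. Hence $\mathsf N(\nu)$ preserves the line $\R e_1$ and the plane spanned by $e_2$ and $e_3$.

For the vertical fall take $k'=e_1$. By Lemma~\ref{lem:torque}, \eqref{eq:evans} becomes the scalar equation
\[
\kappa-\kappa_1(\gamma)+O(\delta)=\gamma\nu/15,
\]
whose remainder is continuous in $\nu$. If $\kappa>\kappa_1$, the intermediate value theorem gives the stated positive root. By \eqref{eq:Vmode} and \eqref{eq:liftexp},
\[
\bigl(1+\tfrac29\nu\bigr)V'_\perp=-\frac{\eps\delta^2}{320s_2}\bigl(e_2+O(\delta)\bigr)\neq0 .
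\]

For the oblique fall we have $N=0$, so $\cN(k)=o(1)$ by \eqref{eq:exp}. Equivariance gives $k_1D\cN(k)e_2=e\times\cN(k)=o(1)$. By Lemma~\ref{lem:torque}, the determinant of \eqref{eq:evans} on the plane spanned by $e_2$ and $e_3$ is $(c_0\delta^4)^2$ times
\[
\frac{\gamma\nu}{15}\Bigl(\frac{\gamma\nu}{15}-E(X_o,0)+\gamma+O(\delta)\Bigr)+o(1).
\]
If $\kappa>\kappa_2$, then $X_o>X_\gamma$, and so $E(X_o,0)>\gamma$. The determinant therefore changes sign within $O(\delta)$ of the stated positive value of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:informal}]
Let $\mathcal C$ be a closed disc in $\{\gamma>0,\ \kappa>\kappa_2(\gamma)\}$. Theorems~\ref{thm:exist} and~\ref{thm:unstable} then apply on a nonempty open set of quadruples $(\kappa,\gamma,\delta,\eps)$. Reflection in a vertical plane reverses the handedness of the helix.

These quadruples depend continuously on the physical parameters. Each of them is attained if $\eps_0$ is small: take $R=\rout=\muout=1$, $\muin=1/m$, $\sigma=\Rey/\delta$ and
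\[
\rin=\frac{\eps}{m^2\Rey}=\frac1{\bar r\bar m^2\eps^4}>1,
\]
and choose $g$ so that $V_s=\Rey$. As $\eps\to0$, the density ratio takes all sufficiently large values.
\end{proof}

\begin{remark}\label{rem:stab}
Formally, Lemma~\ref{lem:torque} suggests that, on a slow time scale, the spin follows
\[
\dot X=X\bigl(\kappa-\gamma-P(X,Y)\bigr),\qquad \dot Y=Y\bigl(E(X,Y)-\gamma\bigr).
\]
At $(X_*,Y_*)$ the Jacobian matrix has trace $X(Y-\partial_XP)<0$ and determinant $-X^2Y\Psi'(X)>0$. The helical state is thus asymptotically stable for this planar system. We expect the helical fall to be orbitally stable for \eqref{eq:evol}, but we have not proved this.
\end{remark}

\appendix

\section{Derivation of the equations in the moving frame}\label{app}

In both phases, subtract the hydrostatic pressure $\rout g\,x_3$. This does not change the jump of the stress. It removes gravity from the outer equation and leaves the force $(\rin-\rout)ge$ in the drop. Also subtract the constant $2\sigma/R$ from the inner pressure.

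Measure lengths in units of $R$, velocities in units of $V_s$, time in units of $R/(mV_s)$, and stresses in units of $\muout V_s/R$. The centroid $\bar x$ then satisfies $\dot{\bar x}=m^{-1}V$. In the coordinates $y=x-\bar x(t)$, the material derivative is
\[
\frac{V_s}{R}\bigl(m\partial_t+(\mathsf u-V)\cdot\nabla\bigr).
\]
Outside the drop $\mathsf u=v$, which gives the second line of \eqref{eq:evol}. Inside, $\mathsf u=V+mu$. Since $m\muin=\muout$, the inner stress is $T(u,p)$. The acceleration carries the factor $\rin m^2V_sR/\muout=\eps$, and the weight becomes $\frac92e$ by the definition of $V_s$. This gives the first line. The interface conditions transform directly.

For a relative equilibrium, $u(t,y)=\mathcal R_{\alpha t}u(0,\mathcal R_{-\alpha t}y)$, and likewise for $v$. Hence $\partial_tu=\alpha\cZ u$, $\partial_tv=\alpha\cZ v$, $\dot V=\alpha e\times V$ and $V_\Gamma=\alpha(e\times y)\cdot n$. This gives \eqref{eq:steady}. All steps are reversible. Integration of $\dot{\bar x}=m^{-1}\mathcal R_{\alpha t}V$ yields the trajectories described in the introduction.

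\end{document}
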